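\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\setlist[enumerate]{label=\textup{(\thethm.\arabic*)},itemsep=.6ex}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bi}{\mathbf i}
\newcommand{\sO}{\mathscr O}
\newcommand{\sP}{\mathscr P}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\HH}{\mathrm H}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}
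\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Dom}{Dom}

\title[The Kodaira problem for singular models]{The Kodaira problem for arbitrarily singular bimeromorphic models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension at least six, we construct a compact K\"ahler manifold none of whose bimeromorphic models, however singular, admits an algebraic approximation. Voisin's uniruled examples have the same property. This answers a question of Graf and Schwald and disproves the modified Kodaira conjecture of H\"oring and Peternell. The obstruction is present on every Zariski-open subset, where it rules out meromorphic functions for all nearby complex structures. We also give K\"ahler manifolds that are not bimeromorphic to any component, of any multiplicity, of a limit of projective varieties.
\end{abstract}

\maketitle

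\section{Introduction}

The Kodaira problem asks whether every compact K\"ahler manifold is a limit of projective ones, that is, whether it has an \emph{algebraic approximation} (Definition~\ref{def approx}). This is true for surfaces~\cite{Kod63} and threefolds~\cite{Lin17}. Voisin showed that it fails in all higher dimensions~\cite{Voi04}. In even dimension $\ge 10$, she went on to construct uniruled manifolds $X_{\mathrm{Voi}}$ for which no \emph{smooth} bimeromorphic model is approximable~\cite{Voi06}. Since the good models of bimeromorphic geometry are usually singular, one version of the problem survived these examples.

\begin{ques}[Kodaira problem for singular models] \label{question}
Does every compact K\"ahler manifold have a bimeromorphic model, possibly singular, that admits an algebraic approximation?
\end{ques}

The \emph{modified Kodaira conjecture} of H\"oring and Peternell~\cite{HP17} predicts that it does, and even that the model can be chosen terminal. For non-uniruled manifolds, the expected model is a minimal one. Hacon and Wang~\cite{HW26} recently proved that minimal models are indeed approximable, extending the $K$-trivial case of~\cite{BGL22}.

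In the uniruled case, Graf and Schwald~\cite{GS20} showed that a natural terminal model $X_{\mathrm{GS}}$ of $X_{\mathrm{Voi}}$ is not approximable. They left open whether some other singular model is. Their proof resolves the singularities in families and then applies Voisin's topological obstruction, so it needs all deformations to be locally trivial. The non-approximable singular spaces of~\cite[Thm.~1.3]{HW26} and~\cite{Jia26} are likewise individual models, whose deformations can be controlled. On an arbitrary model, singularities may be smoothed, and the topology of the nearby fibres is unknown.

We answer Question~\ref{question} in the negative, by an obstruction that does not involve the singular points at all.

\begin{thm}[No model is approximable] \label{main}
For every $d \ge 6$ there is a simply connected uniruled compact K\"ahler manifold $X$ of dimension $d$ such that the following hold.
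\begin{enumerate}
\item \label{main.model} No reduced compact complex space bimeromorphic to $X$ admits an algebraic approximation.
\item \label{main.comp} Let $\sX \to (S,0)$ be proper and flat. Assume that $X$ is bimeromorphic to an irreducible component of $\sX_0$ along which $\sX_0$ is generically reduced. Then every fibre near $0$ contains a $d$-dimensional subvariety of algebraic dimension zero. In particular, it is not Moishezon.
\item \label{main.local} Let $U \subset X$ be non-empty and Zariski-open, and let $U_1 \subset U_2 \subset \cdots$ be connected open sets with union $U$. Let $J_k$ be complex structures on $U_k$ that converge to the given one, smoothly on compact sets. Then for $k \gg 0$, every meromorphic function on $(U_k, J_k)$ is constant.
\end{enumerate}
Voisin's manifolds $X_{\mathrm{Voi}}$ also have these three properties.
\end{thm}

The models in~\ref{main.model} need not be normal, and neither they nor their deformations need be K\"ahler. The main statement is~\ref{main.local}. It says in particular that no non-empty Zariski-open subset of $X$ is a limit of projective manifolds in the sense of Cheeger and Gromov.

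The reducedness assumptions cannot be dropped for Voisin's examples. For other examples they can.

\begin{thm}[Multiple components] \label{mult}
\leavevmode
\begin{enumerate}
\item \label{mult.no} For every even $d \ge 10$ there is a $d$-dimensional compact K\"ahler manifold $X$ for which~\ref{main.comp} holds without any reducedness assumption. Thus $X$ is not bimeromorphic to a component of any approximable complex space.
\item \label{mult.yes} The space $X_{\mathrm{GS}}$ carries a non-reduced structure of multiplicity two that does admit an algebraic approximation.
\end{enumerate}
\end{thm}

Following Voisin, we work with $(\bP^1)^r$-bundles over tori which have a large field of endomorphisms, and we encode these endomorphisms by Chern classes. Our starting point is that the open $(\CC^*)^r$-bundle inside such a space is pseudoconcave, because its curvature is indefinite in every direction. It stays pseudoconcave when the preimage of any subvariety of the torus is removed. Estimates for the $\db$-Neumann problem then show that each nearby complex structure again comes from a $(\CC^*)^r$-bundle over a torus (Theorem~\ref{stable}). In our examples that torus cannot move.

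Perturbations of concave domains were studied by Hamilton~\cite{Ham77}, who proves rigidity when $\HH^1$ of the tangent bundle vanishes, and by Marinescu~\cite{Mar04}, who gives conditions for the Moishezon property to persist. See~\cite{Lau11} for CR manifolds. The opposite question, whether a K\"ahler manifold can \emph{specialize} to a singular projective variety, is treated in~\cite{Voi21}.

\subsection*{Open questions}

Our construction uses a torus of dimension at least four and at least two line bundles. It therefore says nothing about Question~\ref{question} in dimensions four and five. We also do not know whether a uniruled K\"ahler manifold can have an approximable singular model without having an approximable smooth one.

\section{Basic facts and definitions}

\subsection*{Complex spaces}

A \emph{subvariety} is an irreducible reduced closed analytic subspace. \emph{Zariski-open} sets are complements of closed analytic subsets. A compact variety has \emph{algebraic dimension zero} if all its meromorphic functions are constant. Subvarieties of Moishezon spaces are Moishezon.

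\begin{dfn}[Algebraic approximations] \label{def approx}
An \emph{algebraic approximation} of a compact complex space $X$, reduced or not, is a proper flat morphism $\sX \to (S,0)$ with $\sX_0 \cong X$ such that $\sX_{s_k}$ is projective for some sequence $s_k \to 0$.
\end{dfn}

\subsection*{Perturbations}

Complex structures on manifolds are always integrable.

\begin{dfn}[Barren manifolds]
A \emph{perturbation} of a complex manifold $(U,J)$ is a sequence of open sets $U_k \subset U$ with complex structures $J_k$, such that each compact subset of $U$ lies in almost all $U_k$, and $J_k \to J$ on it in the $C^\infty$ topology.

We call $U$ \emph{barren} if, for every perturbation, only finitely many $(U_k,J_k)$ carry a meromorphic function that is nowhere locally constant. A compact variety $X$ is \emph{generically barren} if every non-empty Zariski-open subset of $X$ contained in $X_{\mathrm{reg}}$ is barren.
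\end{dfn}

Perturbations can be restricted to open subsets. Hence a manifold with a non-empty barren open subset is barren, and being generically barren is a bimeromorphic invariant.

\subsection*{Concave manifolds}

We write $\Hess \rho$ for the complex Hessian of a real function $\rho$, viewed as a Hermitian form on $(1,0)$-vectors.

\begin{dfn}[Concave exhaustions]
A smooth proper function $\rho \colon U \to [0,\infty)$ is a \emph{concave exhaustion} if at every point of $\{\rho \ge 1\}$ we have $\partial \rho \ne 0$ and $\Hess \rho$ has at least two negative eigenvalues on $\ker \partial \rho$. We put $\Omega_c = \{\rho < c\}$ for $c > 1$.
\end{dfn}

\begin{thm}[Extension theorems] \label{AG}
Let $\rho$ be a concave exhaustion of $U$.
\begin{enumerate}
\item \label{AG.1} For $q \le 1$, the space $\HH^q(U,\sO)$ is finite-dimensional and restricts isomorphically to $\HH^q(\Omega_c,\sO)$.
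\item \label{AG.2} A class in $\HH^2(U,\sO)$ that vanishes on every $\Omega_c$ is zero.
\item \label{AG.3} Every meromorphic function on $\Omega_c$ extends to $U$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\chi(t) = \int_t^\infty \exp(-\int_0^s \lambda)\, ds$, where the smooth function $\lambda \ge 1$ is sufficiently large. Then
\[ \Hess(\chi \circ \rho) = |\chi'(\rho)| \big( -\Hess \rho + \lambda(\rho) |\partial \rho|^2 \big) \]
has at least three positive eigenvalues on $\{\rho \ge 1\}$. So~\ref{AG.1} is the theorem of Andreotti and Grauert~\cite[Th\'eor\`emes~14 and~15]{AG62}; see also~\cite[\S 15]{HL88}. It gives $\varprojlim^1 \HH^1(\Omega_c,\sO) = 0$, and this group is the kernel of $\HH^2(U,\sO) \to \varprojlim \HH^2(\Omega_c,\sO)$. Finally, by Levi's theorem~\cite[Ch.~1]{Siu74}, meromorphic functions extend across boundary points at which the Levi form has a negative eigenvalue. Applying this to the successive level sets of $\rho$ gives~\ref{AG.3}.
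\end{proof}

\section{Concave bundles: construction and properties}

In this section we introduce the manifolds to be perturbed. We construct concave exhaustions on them, compute their cohomology in low degrees, and show that they have no non-constant meromorphic functions.

Let $A = V/\Lambda$ be a complex torus of dimension $m$ with a flat Hermitian metric. Here $V$ is a real vector space with a complex structure $I$. Let $L_1, \dots, L_r$ be holomorphic line bundles on $A$, with Hermitian metrics whose Chern forms $a_1, \dots, a_r$ are constant. Write $a_\xi = \sum \xi_j a_j$ for $\xi \in \R^r$. Consider
\[ \Theta = (L_1 \setminus 0) \times_A \dots \times_A (L_r \setminus 0) \ \subset \ Y = \bP(\sO \oplus L_1) \times_A \dots \times_A \bP(\sO \oplus L_r), \]
and let $p \colon \Theta \to A$ be the projection. The manifold $Y$ is compact K\"ahler.

\begin{dfn}[Concave bundles]
The principal $(\CC^*)^r$-bundle $\Theta$ is \emph{concave} if the following hold.
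\begin{enumerate}
\item \label{C1} $A$ is isogenous to a product of simple non-algebraic tori, each of dimension at least three.
\item \label{C2} For $\xi \in \R^r \setminus 0$, the Hermitian form of $a_\xi$ has at least two positive and two negative eigenvalues.
\item \label{C3} We have $1 \le r < m$, and $a_\xi$ is non-degenerate for $\xi \in \Q^r \setminus 0$.
\end{enumerate}
\end{dfn}

For the rest of this section and the next, $\Theta$ is concave, $Z \subsetneq A$ is a non-empty closed analytic subset, and
\[ U = \Theta \setminus p^{-1}(Z). \]

\begin{lem}[Subvarieties of $A$] \label{subtori}
The irreducible components $Z_1, \dots, Z_N$ of $Z$ are translates of subtori of codimension at least three.
\end{lem}

\begin{proof}
By~\cite[Thm.~10.9]{Uen75}, each $Z_j$ is the preimage of a projective subvariety of a quotient torus of $A$. Up to translation, that subvariety generates an abelian variety. By~\ref{C1}, every non-zero subquotient of $A$ is non-algebraic and has dimension at least three. Both claims follow.
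\end{proof}

\subsection{The exhaustion}

Define $u \colon \Theta \to \R^r$ by $u_j(x) = \log |x_j|^2$, and put $\mu_j = \partial u_j$. The $\mu_j$ are the connection forms of the Chern connections, and
\[ d\mu_j = -2\pi i \, p^* a_j. \]
We write $(1,0)$-vectors on $\Theta$ as pairs $(v,y) \in \CC^m \times \CC^r$ by means of $(dp, \mu)$. Then
\[ \partial |u|^2 (v,y) = 2 u \cdot y, \qquad \Hess |u|^2 (v,y) = 2|y|^2 + H_u(v), \]
where $H_\xi$ is a fixed non-zero real multiple of the Hermitian form of $a_\xi$. By~\ref{C2} and the compactness of the unit sphere, there is a $\delta > 0$ such that for each $\xi$ we have $H_\xi(v) \le -\delta |\xi| |v|^2$ on some complex two-plane.

Let $d_j$ be the distance to $Z_j$, and put $\ell_j = \log d_j^2$. Choose smooth functions $w_j \le 0$ on $A \setminus Z_j$ that equal $-\log(-\ell_j)$ near $Z_j$. Put $w = \sum w_j$.

\begin{prp}[Concavity of $U$] \label{exhaustion}
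For small $\eps > 0$, the function $\rho = |u|^2 - \eps \, w \circ p$ is a concave exhaustion of $U$. The bound on $\eps$ depends only on $A$, $w$ and the forms $a_j$.
\end{prp}

\begin{proof}
Clearly $\rho$ is proper and non-negative. Near $Z_j$, the function $\ell_j$ is plurisubharmonic, and $\Hess \ell_j(v) + |\partial \ell_j(v)|^2 = |v'|^2/d_j^2$, where $v'$ is the component of $v$ normal to $Z_j$. Moreover,
\[ \Hess w_j = \frac{\Hess \ell_j}{|\ell_j|} + \frac{|\partial \ell_j|^2}{\ell_j^2}. \]
Near $Z_j$ we thus have $\Hess w_j \ge |\partial w_j|^2$ and $\Hess w_j(v) \ge e^{|\ell_j|} \ell_j^{-2} |v'|^2$. Summing over $j$, we find a constant $C$ with
\begin{align*}
\Hess w(v) & \ge N^{-1} |\partial w(v)|^2 - C|v|^2 && \text{on } A \setminus Z, \tag{a} \\
\Hess w(v) & \ge \big( e^{|\ell_j|} \ell_j^{-2} - C \big) |v|^2 && \text{near $Z_j$, for $v$ normal to $Z_j$.} \tag{b}
\end{align*}

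Next, $w$ has no critical points near $Z$. Indeed, take flat coordinates centred at a point of $Z$. The components through this point become linear subspaces. For $z \notin Z$ near the origin, let $n \ne 0$ be the component of $z$ orthogonal to their intersection. For each of these components, the derivative of $w_j$ at $z$ in the direction $n$ is $2/|\ell_j| > 0$. For at least one of them, $d_j(z)$ is comparable to $|n|$. The remaining $w_j$ contribute $O(|n|)$, which is small compared with $1/|\log|n||$. So $dw(n) > 0$.

Now consider a point with $\rho \ge 1$. Assume first that $|u|^2 \ge \frac12$. Then $\partial \rho \ne 0$. Given $v$, put $y = \eps \, \partial w(v) \, u/(2|u|^2)$, so that $(v,y) \in \ker \partial \rho$. For $\eps \le 1/N$, inequality~(a) gives
\[ \Hess \rho(v,y) \le \eps^2 |\partial w(v)|^2 + H_u(v) - \eps \Hess w(v) \le H_u(v) + \eps C |v|^2. \]
If $\eps C < \delta/\sqrt 2$, this is negative definite on a two-plane.

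Assume now that $|u|^2 < \frac12$. Then $-w_j > 1/(2N\eps)$ for some $j$. For small $\eps$, the image of the point is therefore close to $Z_j$, and $|\ell_j| > e^{1/(2N\eps)}$. In particular $\partial w \ne 0$, and hence $\partial \rho \ne 0$. On this region, $\eps e^{|\ell_j|} \ell_j^{-2}$ tends to infinity uniformly as $\eps \to 0$. By~(b), the form $\Hess \rho(v,0) = H_u(v) - \eps \Hess w(v)$ is negative definite on the normal space of $Z_j$. That space has dimension at least three, so it meets $\ker \partial w$ in dimension at least two.
\end{proof}

We fix such an $\eps$, and with it the domains $\Omega_c \subset U$.

\subsection{Cohomology and meromorphic functions}

\begin{lem}[Cohomology in low degrees] \label{cohomology}
The pullback maps from $\HH^q(A,\sO)$ to $\HH^q(\Theta,\sO)$ and to $\HH^q(\Omega_c,\sO)$ are bijective for $q \le 1$. For $q = 2$, the first map is injective, and so is the second if $c \gg 0$.
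\end{lem}

\begin{proof}
As $p^{-1}(Z)$ has codimension at least three, $\HH^q(\Theta,\sO) \to \HH^q(U,\sO)$ is bijective for $q \le 1$ and injective for $q = 2$, by~\cite{Sch61}. In view of Theorem~\ref{AG} and the finite dimension of $\HH^2(A,\sO)$, it suffices to prove the claims about $\Theta$. We also see that $\HH^q(\Theta,\sO)$ is finite-dimensional for $q \le 1$.

Compute $\HH^q(\Theta,\sO)$ from the preimage of a finite cover of $A$ by small balls. This is a Stein cover, and $(S^1)^r$ acts continuously on its \v Cech complex of Fr\'echet spaces. The part of weight $\chi \in \Z^r$ is the \v Cech complex of $L^{-\chi} = \bigotimes L_j^{-\chi_j}$. It is a direct summand, by Fourier projection. Taking $\chi = 0$ gives injectivity in all degrees.

For $q \le 1$, the coboundaries have finite codimension in the cocycles, so they are closed. Hence $\HH^q(\Theta,\sO)$ is a continuous finite-dimensional representation. It is the sum of its weight spaces $\HH^q(A,L^{-\chi})$. For $\chi \ne 0$ these vanish by~\cite[Thm.~3.4.5]{BL04}, because the curvature has at least two negative eigenvalues.
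\end{proof}

\begin{prp}[Subvarieties and functions] \label{nofunctions}
\leavevmode
\begin{enumerate}
\item \label{nf.1} Every meromorphic function on $\Omega_c$ is constant.
\item \label{nf.2} If a subvariety $W \subsetneq Y$ meets $\Theta$, then it does not surject onto $A$.
\end{enumerate}
\end{prp}

\begin{proof}
We first show that $\HH^2(A,\Q) \to \HH^2(\Theta,\Q)$ is surjective. In the Leray spectral sequence we have $E_2 = \HH^*(A,\Q) \otimes \bigwedge(\theta_1, \dots, \theta_r)$ with $d_2 \theta_j = a_j$. It suffices to see that $d_2$ is injective on $E_2^{0,2}$ and on $E_2^{1,1}$. The first holds because the $a_j$ are linearly independent. For the second, let $\sum x_j \wedge a_j = 0$ be a non-trivial relation with $x_j \in \HH^1(A,\Q)$. After a rational change of basis of the $a_j$, the non-zero $x_j$ are linearly independent. Say they are $x_1, \dots, x_s$. Then $x_1 \wedge \dots \wedge x_s \wedge a_1 = 0$. So $a_1$ vanishes on a subspace of $V$ of dimension $2m - s > m$, contradicting~\ref{C3}.

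Next we show that every effective divisor $D$ on $\Theta$ is zero. After passing to a multiple, $c_1(D) = p^* h$ with $h \in \HH^2(A,\Z)$. By Lemma~\ref{cohomology} for $q = 2$, the image of $h$ in $\HH^2(A,\sO)$ is zero. The exponential sequence and the case $q = 1$ now give $\sO(D) \cong p^* M$ for a line bundle $M$ on $A$. Expand a section defining $D$ in a Laurent series along the fibres. The coefficients are sections of the bundles $M \otimes L^{-\chi}$. By Lemma~\ref{subtori}, $A$ contains no hypersurface, so a non-zero coefficient trivializes $M \otimes L^{-\chi}$. This can happen for only one $\chi$. Thus the section is a nowhere vanishing monomial, and $D = 0$.

A meromorphic function on $\Omega_c$ extends to $U$ by~\ref{AG.3}, and then to $\Theta$ for reasons of codimension. It has no poles, so it is constant by Lemma~\ref{cohomology}. This is~\ref{nf.1}.

For~\ref{nf.2}, let $Y_s$ be the fibre product of the first $s$ factors of $Y$, with $Y_0 = A$. Let $s$ be minimal such that $W \to Y_s$ is not surjective. If $s > 0$, then the image is a hypersurface, and it pulls back to a non-zero divisor on $\Theta$. Hence $s = 0$.
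\end{proof}

\section{Concave bundles are stable under perturbation}

The manifold $\Theta$ has some evident deformations. Let $I'$ be a complex structure on $V$ for which all $a_j$ have type $(1,1)$, and let $\tau = (\tau_1, \dots, \tau_r)$ be purely imaginary constant $1$-forms on $A$. The forms $\mu_j - p^* \tau_j$ define unitary connections with Chern forms $a_j$. These connections make the $L_j$ into holomorphic line bundles on $(A,I')$. We denote the resulting complex structure on $\Theta$ by $J(I',\tau)$. Its $(1,0)$-forms are spanned by those of $(A,I')$ and the $\mu_j - p^* \tau_j$. We show in this section that these deformations account for all perturbations of $U$.

\begin{thm}[Stability] \label{stable}
Let $(U_k,J_k)$ be a perturbation of $(U,J)$, and let $c > 1$. For $k \gg 0$ there are $(I_k,\tau_k)$ as above, tending to $(I,0)$, such that $\big( \Omega_c, J(I_k,\tau_k) \big)$ is biholomorphic to an open subset of $(U_k,J_k)$.

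Suppose in addition that a finite group $G$ acts holomorphically on $U$ and by group automorphisms on $A$, that $p$ is equivariant, and that $G$ preserves each $(U_k,J_k)$. Then $I_k$ can be chosen to commute with $G$.
\end{thm}

\subsection{Auxiliary results}

Fix one of the domains $\Omega = \Omega_c$, and let $J_k \to J$ be any smoothly convergent sequence of complex structures on $\overline\Omega$. Choose $J_k$-Hermitian metrics converging smoothly to a $J$-Hermitian one. Their $L^2$-norms are uniformly equivalent, and we write $\| \cdot \|$ for all of them. Let $\db_k$ be the maximal closed extension of the Cauchy--Riemann operator of $J_k$, and $\db_k^*$ its Hilbert space adjoint. Constants are independent of $k$.

For a fixed complex structure, the next lemma is a classical result of Kohn and H\"ormander. We go through the proof because we need uniformity in $k$.

\begin{lem}[Uniform compactness] \label{compact}
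Let $q \in \{0,1\}$, and let $\alpha_k \in \Dom \db_k \cap \Dom \db_k^*$ be $(0,q)$-forms for $J_k$. If
\[ Q(\alpha_k) = \|\alpha_k\|^2 + \|\db_k \alpha_k\|^2 + \|\db_k^* \alpha_k\|^2 \]
is bounded, then a subsequence of $(\alpha_k)$ converges in $L^2(\Omega)$.
\end{lem}

\begin{proof}
Forms that are smooth on $\overline\Omega$ are dense in the graph norm~\cite[\S 1.2]{Hor65}, so we may assume that $\alpha_k$ is smooth. We localize by a partition of unity. In the interior, G\r{a}rding's inequality and Rellich's lemma apply. We may therefore assume that the $\alpha_k$ are supported in a small neighbourhood of a point $x \in \partial \Omega$.

Let $d = \dim \Omega$. Choose an orthonormal frame $X_1, \dots, X_d$ of $(1,0)$-fields for $J$ such that $X_1, \dots, X_{d-1}$ are tangent to $\partial \Omega$ and diagonalize the Levi form at $x$, with eigenvalues $\lambda_i$. Projection and orthonormalization give frames for $J_k$ with the same tangency property, and these converge smoothly to the given frame. From now on we work with $J_k$ and drop the index $k$. Let $(\lambda_{ij})$ be the Levi matrix, let $\alpha_j$ be the components of $\alpha$, and put $E(\alpha)^2 = \|\alpha\|^2 + \sum \|\bar X_i \alpha_j\|^2$. Integration by parts gives the identities
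\begin{align*}
Q(\alpha) & = E(\alpha)^2 + \int_{\partial \Omega} \sum_{i,j<d} \lambda_{ij} \alpha_i \bar\alpha_j + O\big( \|\alpha\| \, E(\alpha) \big), \\
\|\bar X_i f\|^2 & = \|X_i f\|^2 - \int_{\partial \Omega} \lambda_{ii} |f|^2 + O\big( \|f\| \, E(f) \big) \qquad (i < d),
\end{align*}
see~\cite[\S 3.2]{FK72}. For $q = 0$, the first boundary integral is absent. The error terms involve only derivatives of bounded order of the frame and the volume form, so they are uniform in $k$.

Let $\lambda^-$ be the sum of the $|\lambda_i|$ over the negative eigenvalues. As there are at least two of these, we can choose $0 < \theta < 1$ with $\lambda_j + \theta \lambda^- > 0$ for all $j$. For each $i$ with $\lambda_i < 0$, apply the second identity to the portion $\theta \|\bar X_i \alpha_j\|^2$ of $E(\alpha)^2$. If the neighbourhood is small and $k$ is large, the total boundary integrand becomes uniformly positive definite. Absorbing the errors, we get
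\[ E(\alpha)^2 + \int_{\partial \Omega} |\alpha|^2 \le C \, Q(\alpha). \]

Let $f$ be a component of $\alpha$, and let $t$ be the distance to $\partial \Omega$ in the limit metric. Integrating by parts, we see that $\int t |X_i f|^2 - \int t |\bar X_i f|^2$ is a sum of terms $\int b \, (\bar X_j f) \bar f$ and $\int b \, (X_j f) \bar f$, with coefficients $b$ bounded in $C^1$. After a further integration by parts in the terms of the second kind, all of them are bounded by $C \big( E(f)^2 + \int_{\partial \Omega} |f|^2 \big)$. Hence $\int t |\nabla f|^2$ is bounded.

Use collar coordinates $(y,t)$, and let $f$ vanish for $t \ge t_0$. By Cauchy--Schwarz,
\[ |f(y,t)|^2 \le \log(t_0/t) \int_0^{t_0} s \, |\partial_s f(y,s)|^2 \, ds. \]
So the $L^2$-norm of $f$ on $\{t < t_1\}$ tends to zero with $t_1$, uniformly in $k$. On $\{t > t_1\}$ we have an $H^1$-bound, and Rellich's lemma finishes the proof.
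\end{proof}

Let $\Gamma = \HH^1(A,\sO)$ be the space of constant $(0,1)$-forms on $(A,I)$. For $\gamma \in \Gamma$ and a function $f \in \Dom \db_k$ of mean zero (for the limit metric), put
\[ D_k(f,\gamma) = \db_k f + (p^* \gamma)^{0,1}. \]
Here and below, types of forms on $\Omega$ refer to $J_k$. Since $p^* \gamma$ is closed and $J_k$ is integrable, $\db_k D_k = 0$.

\begin{prp}[Uniform solvability] \label{solve}
There is a constant $C$ such that the following hold for $k \gg 0$.
\begin{enumerate}
\item \label{solve.1} $\|f\| + |\gamma| \le C \|D_k(f,\gamma)\|$ for all $(f,\gamma)$.
\item \label{solve.2} Every $(0,1)$-form $\alpha \in \Dom \db_k$ can be written as $\alpha = D_k(f,\gamma) + \beta$, with $\|f\| + |\gamma| \le C\|\alpha\|$ and $\|\beta\| \le C \|\db_k \alpha\|$.
\end{enumerate}
\end{prp}

\begin{proof}
If~\ref{solve.1} fails, then along a subsequence we have $\|f_k\| + |\gamma_k| = 1$ and $D_k(f_k,\gamma_k) \to 0$. By Lemma~\ref{compact}, we may assume that $(f_k,\gamma_k)$ converges to a non-zero pair $(f,\gamma)$. Then $\db f + p^* \gamma = 0$. By Lemma~\ref{cohomology}, $\gamma = 0$ and $f$ is constant. As $f$ has mean zero, this is a contradiction.

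We note a consequence. If $f \in L^2_{\mathrm{loc}}(\Omega)$ and $\db f \in L^2(\Omega)$, then $f \in L^2(\Omega)$. Indeed, for $c_\nu \nearrow c$ there are diffeomorphisms $\overline\Omega_c \to \overline\Omega_{c_\nu}$ converging smoothly to the identity. Apply~\ref{solve.1} to the pullbacks of $J$. We obtain constants $b_\nu$ such that the norms $\|f - b_\nu\|_{L^2(\Omega_{c_\nu})}$ are bounded. Restriction to a fixed ball shows that the $b_\nu$ are bounded, and so $f \in L^2(\Omega)$.

By~\ref{solve.1}, the image of $D_k$ is closed. Let $\beta$ be the component of $\alpha$ orthogonal to it. Then the first estimate in~\ref{solve.2} holds, and we have $\db_k \beta = \db_k \alpha$ and $\db_k^* \beta = 0$. If the second estimate fails, then along a subsequence there are $\beta_k \perp \operatorname{im} D_k$ with $\|\beta_k\| = 1$ and $\db_k \beta_k \to 0$. By Lemma~\ref{compact}, we may assume that they converge to a form $\beta \ne 0$. For the structure $J$, this is a $\db$-closed $(0,1)$-form, orthogonal to $p^* \Gamma$ and to $\db \, C^\infty(\overline\Omega)$. By density, it is orthogonal to the whole image of $\db$. But Lemma~\ref{cohomology} gives $\beta = \db f + p^* \gamma$ with $f \in L^2_{\mathrm{loc}}(\Omega)$, and we have just seen that then $f \in L^2(\Omega)$. So $\beta = 0$, a contradiction.
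\end{proof}

Suppose that $\db_k \alpha_k = 0$ and that $\alpha_k \to 0$ in $C^\infty(\overline\Omega)$. Then~\ref{solve.2} and interior elliptic estimates give
\[ \alpha_k = \db_k f_k + (p^* \gamma_k)^{0,1}, \qquad \gamma_k \to 0, \qquad f_k \to 0 \text{ in } C^\infty_{\mathrm{loc}}(\Omega). \tag{$*$} \]

\subsection{Proof of Theorem~\ref{stable}}

Choose $c_2 > c + 1$ such that $\HH^2(A,\sO)$ injects into $\HH^2(\Omega_{c_2},\sO)$. Then choose $c_1$ such that $G \cdot \overline\Omega_{c_2} \subset \Omega_{c_1}$. Throughout, $k$ is large.

\smallskip\noindent\emph{Step 1: The map to the torus persists.}
Let $\lambda_1, \dots, \lambda_m$ be a basis of the constant $(1,0)$-forms on $(A,I)$. The forms $(p^* \lambda_j)^{0,1}$ are $\db_k$-closed and tend to zero. Applying $(*)$ on $\Omega_{c_1}$, we find $f_{j,k} \to 0$ and $\gamma_{j,k} \to 0$ such that
\[ p^* \lambda_{j,k} - df_{j,k} \ \text{ has type } (1,0), \qquad \text{where } \lambda_{j,k} = \lambda_j - \gamma_{j,k}. \]
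The $\lambda_{j,k}$ are a basis of the $(1,0)$-forms of a complex structure $I_k$ on $V$, and $I_k \to I$. Define $v_k \colon \Omega_{c_1} \to V$ by $\lambda_{j,k}(v_k) = -f_{j,k}$. Then
\[ p_k = p + v_k \colon (\Omega_{c_1}, J_k) \longrightarrow (A, I_k) \]
is holomorphic, and $v_k \to 0$ in $C^\infty(\overline\Omega_{c_2})$.

\smallskip\noindent\emph{Step 2: $I_k$ commutes with $G$.}
Let $g \in G$, and let $\lambda$ be a constant $(1,0)$-form for $I_k$. Write $g^* \lambda = \lambda' + \gamma$, where $\lambda'$ is another such form and $\gamma \in \Gamma$. By Step~1, both $(p^* \lambda)^{0,1}$ and $(p^* \lambda')^{0,1}$ are $\db_k$-exact on $\Omega_{c_1}$. As $g$ is $J_k$-holomorphic, $(p^* \gamma)^{0,1}$ is $\db_k$-exact near $\overline\Omega_{c_2}$. By~\ref{solve.1}, $\gamma = 0$.

\smallskip\noindent\emph{Step 3: The Chern forms stay of type $(1,1)$.}
Let $\Psi_k(x) \in \Theta$ be the parallel transport of $x$ along the segment $p(x) + t v_k(x)$, $0 \le t \le 1$. Then $p \circ \Psi_k = p_k$, and $\Psi_k$ converges smoothly to the inclusion on $\overline\Omega_{c_2}$. Fix $j$, and let $\eta_k$ be the $(0,2)$-part of $-2\pi i \, a_j$ with respect to $I_k$. The forms $\alpha_k = (\Psi_k^* \mu_j)^{0,1}$ satisfy
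\[ \alpha_k \to 0 \ \text{ in } C^\infty(\overline\Omega_{c_2}), \qquad \db_k \alpha_k = (\Psi_k^* d\mu_j)^{0,2} = p_k^* \eta_k. \]
By~\ref{solve.2}, there are $\beta_k$ on $\Omega_{c_2}$ with $\db_k \beta_k = p_k^* \eta_k$ and $\|\beta_k\| \le C |\eta_k|$.

Suppose that $\eta_k \ne 0$ for infinitely many $k$. Along a subsequence, $\eta_k/|\eta_k|$ converges to a constant $(0,2)$-form $\eta \ne 0$ on $(A,I)$, and $\beta_k/|\eta_k|$ converges weakly to a form $\beta$ of type $(0,1)$ for $J$. Then $\db \beta = p^* \eta$ as currents on $\Omega_{c_2}$. This contradicts the choice of $c_2$. So $\eta_k = 0$, and the real form $a_j$ has type $(1,1)$ for $I_k$.

\smallskip\noindent\emph{Step 4: The embedding.}
Now $(*)$ applies to $\alpha_k$ on $\Omega_{c_2}$ and yields $f_k$ and $\gamma_k$. Put $h_{j,k} = f_k - \gamma_k(v_k)$. Let $\tau_{j,k}$ be the purely imaginary constant $1$-form with the same $(0,1)$-part as $\gamma_k$ for $I_k$. Both tend to zero, and
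\[ (\Psi_k^* \mu_j)^{0,1} = \db_k h_{j,k} + (p_k^* \tau_{j,k})^{0,1}. \]
Using the action of $(\CC^*)^r$, define
\[ F_k = \big( e^{-h_{1,k}}, \dots, e^{-h_{r,k}} \big) \cdot \Psi_k \colon \Omega_{c_2} \longrightarrow \Theta. \]
Then $p \circ F_k = p_k$, and $F_k^*(\mu_j - p^* \tau_{j,k}) = \Psi_k^* \mu_j - dh_{j,k} - p_k^* \tau_{j,k}$ has type $(1,0)$. Hence $F_k$ is holomorphic from $J_k$ to $J(I_k,\tau_k)$. It converges smoothly to the inclusion on $\overline\Omega_{c+1}$. So for large $k$, it embeds $\Omega_{c+1}$ as an open set containing $\Omega_c$. Its inverse on $\Omega_c$ is the required map. \qed

\subsection{Rigid pairs}

\begin{dfn}[Rigid pairs]
Let $G$ be a finite group of automorphisms of $Y$ that preserves $\Theta$ and covers a faithful action on $A$ by group automorphisms. The pair $(\Theta,G)$ is \emph{rigid} if only finitely many complex structures on $V$ commute with $G$ and make all $a_j$ of type $(1,1)$.
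\end{dfn}

\begin{cor}[Rigid pairs have barren quotients] \label{barren}
If $\Theta$ is concave and $(\Theta,G)$ is rigid, then $Y/G$ is generically barren.
\end{cor}

\begin{proof}
By~\ref{nf.2}, every non-empty Zariski-open subset of $Y/G$ contains a set $U/G$, where $U = \Theta \setminus p^{-1}(Z)$ and $Z \subsetneq A$ is a non-empty $G$-invariant closed analytic subset. After enlarging $Z$, the action on $U$ is free. A perturbation of $U/G$ pulls back to a $G$-invariant perturbation $(U_k,J_k)$ of $U$. Apply Theorem~\ref{stable}. By rigidity, $I_k = I$ for $k \gg 0$.

Now $J(I,\tau_k)$ makes $\Theta$ into a concave bundle over $A$ with the same forms $a_j$ and the same function $u$. So $\rho$ is still a concave exhaustion, and~\ref{nf.1} applies to $\big( \Omega_c, J(I,\tau_k) \big)$. Therefore every meromorphic function on $(U_k,J_k)$ is constant on some open subset. The same then holds on $U_k/G$.
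\end{proof}

\section{Rigid concave bundles exist}

\subsection{Three constructions}

Let $K = \Q(\phi)$ be a number field of degree $e \ge 3$ with at most one real place, whose normal closure has Galois group $\mathfrak S_e$. Such fields exist for every $e$. Indeed, the Galois group of a monic integral polynomial can be forced to be $\mathfrak S_e$ by congruences modulo $30$, and then one adds a large multiple of $30$; see~\cite[\S 3.1]{GS20}. The only subfields of $K$ are $\Q$ and $K$. We write $K_\R = K \otimes \R = \prod_v K_v$, with trace $\Tr \colon K_\R \to \R$.

\begin{cons}[Voisin's example] \label{ex1}
We recall the construction of~\cite{Voi06} in the form of~\cite[\S 3.2]{GS20}. Let $e = 2n \ge 8$. Let $T$ be the quotient of $K_\R$ by a $\phi$-stable lattice in $K$, with complex structure given by an element $\iota \in K_\R$ of square $-1$. On $A = T \times T^\vee$, let $\sP$ be the Poincar\'e bundle and $\sP_\phi = (\phi, \mathrm{id})^* \sP$. Take $L_1 = \sP^2$ and $L_2 = \sP_\phi^2$, so that
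\[ Y = \bP(\sP \oplus \sP^{-1}) \times_A \bP(\sP_\phi \oplus \sP_\phi^{-1}). \]
The involutions $(-1,1)$ and $(1,-1)$ of $A$ lift to $Y$ by exchanging the two summands in each factor. The lifts preserve $\Theta$ and generate a group $G \cong (\Z/2)^2$. By definition $X_{\mathrm{GS}} = Y/G$, and $X_{\mathrm{Voi}}$ is a resolution of it.

The trace form identifies $V$ with $K_\R^2$, and then $I = \diag(\iota,-\iota)$. Put $\omega(x,y) = \det(x,y)$. By~\cite[Lemma~5.3]{GS20}, the forms $a_1$ and $a_2$ are non-zero rational multiples of $\Tr \omega(x,y)$ and $\Tr \omega(x,\phi y)$.
\end{cons}

For the other two constructions, let $F = \Q(\bi)$ with $\bi^2 = -1$. On $K_\R \otimes_\Q F$, conjugation and imaginary part refer to the factor $F$. Choose $\kappa \in K_\R$ whose components are $\pm 1$ and not all equal. Let $B$ be the $e$-dimensional torus
\[ B = (K_\R \otimes_\Q F) \big/ (\mathcal O_K \otimes \Z[\bi]), \qquad \text{with complex structure } \kappa \bi. \]

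\begin{cons}[Dimension $e + 2$] \label{ex2}
Let $e \ge 4$. Put $A = B$ and $\omega(x,y) = \operatorname{Im}(\bar x y)$, and let $G \cong \Z/4$ be generated by $\bi$. The alternating forms $\Tr \omega(x,y)$ and $\Tr \omega(x,\phi y)$ are rational, and they are invariant under $\kappa \bi$ and $G$. So positive multiples of them are the Chern forms of line bundles $M_1$ and $M_2$. The bundles $L_j = \bigotimes_{g \in G} g^* M_j$ are $G$-linearized, and hence $G$ acts on $Y$, preserving $\Theta$.
\end{cons}

\begin{cons}[Dimension $2e + 4$] \label{ex3}
Let $e \ge 3$. Put $A = B \times B$ and $\omega(x,y) = \operatorname{Im}(\bar x^t y)$, and let $G$ be trivial. Consider the Hermitian matrices
\[ \Sigma_1 = \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix}, \qquad \Sigma_2 = \begin{pmatrix} 0 & -\bi \\ \bi & 0 \end{pmatrix}, \qquad \Sigma_3 = \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix}. \]
The four alternating forms $\Tr \omega(x,y)$ and $\Tr \omega(x, \phi \Sigma_j y)$ are rational and invariant under $\kappa \bi$. Take four line bundles whose Chern forms are positive multiples of these.
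\end{cons}

\subsection{Their properties}

The part of the next lemma concerning $T$ is due to Voisin~\cite{Voi04,Voi06}.

\begin{lem}[Simplicity] \label{simple}
The tori $T$, $T^\vee$ and $B$ are simple and non-algebraic.
\end{lem}

\begin{proof}
Each of them has the form $(E \otimes \R)/\Lambda$, where $E$ is the field $K$ or $K \otimes F$, and its complex structure is an element of $E \otimes \R$. A subtorus gives a $\Q$-subspace $W \subset E$ such that $W \otimes \CC$ is stable under that element, and hence under all its $\operatorname{Aut}(\CC)$-conjugates. We claim that these conjugates generate the algebra $E \otimes \CC$. Then $W$ is an ideal of $E$, which proves simplicity.

View $K \otimes \CC$ as the algebra of functions on the $e$ embeddings of $K$. The group $\operatorname{Aut}(\CC)$ induces all permutations of these embeddings. As $\iota$ is not constant, its conjugates separate points, and the claim follows for $T$ and $T^\vee$. Since $e \ge 3$, the function $\kappa$ takes equal values on some pair of embeddings and different values on another. So the products $\kappa \kappa'$, with $\kappa'$ a conjugate of $\kappa$, separate points. The algebra generated by the $\kappa' \bi$ therefore contains $K \otimes \CC$, and then also $\bi$.

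If one of the tori were algebraic, it would be a simple abelian variety with an action of a field $E$ of degree twice its dimension. Then $E$ would be a CM field~\cite[\S 22]{Mum70}, and its subfield $K$ would be totally real or CM. But $K$ has a complex place and no subfield of index two.
\end{proof}

\begin{prp}[Concavity and rigidity] \label{examples}
In all three constructions, $\Theta$ is concave and $(\Theta,G)$ is rigid.
\end{prp}

\begin{proof}
Condition~\ref{C1} is Lemma~\ref{simple}, and $r < m$ is clear. Rescaling the $a_j$ by rational numbers does not affect the remaining claims. So we may write $a_\xi(x,y) = \Tr \omega(x, \Phi_\xi y)$, where, numbering the coordinates of $\xi$ from zero,
\[ \Phi_\xi = \xi_0 + \xi_1 \phi \qquad \text{or} \qquad \Phi_\xi = \xi_0 + \phi \, (\xi_1 \Sigma_1 + \xi_2 \Sigma_2 + \xi_3 \Sigma_3). \]
The decomposition $V = \bigoplus_v V_v$ according to the places of $K$ is $I$-stable and orthogonal for $a_\xi$.

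Let $v$ be a complex place and $\xi \ne 0$. The image $\phi_v \in K_v = \CC$ is not real, because $\phi$ generates $K$. It follows that $\Phi_\xi$ is invertible on $V_v$. In the first case this is clear. In the second, the product of $\Phi_\xi$ and $2\xi_0 - \Phi_\xi$ is the scalar $\xi_0^2 - \phi_v^2 (\xi_1^2 + \xi_2^2 + \xi_3^2) \ne 0$. If $\xi$ is rational, then $\Phi_\xi$ is defined over $K$, so it is invertible on all of $V$. This proves~\ref{C3}.

Multiplication by $\sqrt{-1} \in K_v$ commutes with $I$ and changes the sign of $a_\xi$ on $V_v$. The Hermitian form of $a_\xi$ on $V_v$ thus has equally many positive and negative eigenvalues. Its signature is $(1,1)$ in Constructions~\ref{ex1} and~\ref{ex2}, where there are at least two complex places. It is $(2,2)$ in Construction~\ref{ex3}, where there is at least one. This proves~\ref{C2}.

Finally, let $I'$ be a complex structure that commutes with $G$ and preserves all $a_\xi$. As $\Tr \omega$ is non-degenerate, $I'$ commutes with every $\Phi_\xi$. In the first two constructions, $I'$ is therefore $K$-linear. Since it commutes with $G$, it lies in $K_\R \times K_\R$ or in $K_\R \otimes F$, respectively. In the third, $I'$ commutes with $(\phi \Sigma_1)^2 = \phi^2$, which generates $K$. So it commutes with the $\Sigma_j$, which generate $\mathrm M_2(F)$ over $\Q$. Hence $I' \in K_\R \otimes F$. All these algebras are finite products of copies of $\CC$, so they contain only finitely many square roots of $-1$.
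\end{proof}

When $G$ is trivial, we can also pass to coverings.

\begin{prp}[Finite covers] \label{covers}
Let $Y$ be as in Construction~\ref{ex3}. Let $C' \to C$ be a finite surjective morphism of compact varieties, with $C$ bimeromorphic to $Y$. Then $C'$ is generically barren.
\end{prp}

\begin{proof}
By~\ref{nf.2}, each non-empty Zariski-open subset of $C'$ contains a connected finite \'etale cover $U'$ of some $\Theta \setminus p^{-1}(Z)$. For reasons of codimension, this cover extends to a finite \'etale cover $\Theta' \to \Theta$.

The group $\pi_1(\Theta)$ is a central extension of $\Lambda$ by $\Z^r$. Let $\Lambda' \subset \Lambda$ be the image of $\pi_1(\Theta')$, and put $\Pi = \pi_1(\Theta') \cap \Z^r$. The action of $\CC^r$ on $\Theta$ lifts to $\Theta'$, and makes it a principal bundle over $A' = V/\Lambda'$ with group $\CC^r/\Pi \cong (\CC^*)^r$. Extension of the structure group to $\CC^r/\Z^r$ gives the pullback of $\Theta$. So the Chern forms of $\Theta'$ and of $\Theta$ have the same rational span. Hence $\Theta'$ is concave and $(\Theta',1)$ is rigid. As $U'$ is the preimage of a Zariski-open subset of $A'$, it is barren by Corollary~\ref{barren}.
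\end{proof}

\section{Barren varieties do not occur in algebraic approximations}

We now pass from perturbations to flat families.

\begin{thm}[Nearby fibres] \label{nearby}
Let $\pi \colon \sX \to (S,0)$ be proper and flat, and let $C$ be a $d$-dimensional irreducible component of $(\sX_0)_{\mathrm{red}}$. Assume one of the following.
\begin{enumerate}
\item \label{nearby.1} $C$ is generically barren, and $\sX_0$ is generically reduced along $C$.
\item \label{nearby.2} Every variety with a finite surjective morphism onto $C$ is generically barren.
\end{enumerate}
Then every fibre near $0$ contains a $d$-dimensional subvariety of algebraic dimension zero.
\end{thm}

\begin{lem}[Submersions give perturbations] \label{submersion}
Let $\pi \colon \sX \to S$ be a proper morphism to a manifold. Assume that $\pi$ is smooth along a non-empty barren open subset $U \subset \sX_0$ of dimension $d$. Then every fibre near $0$ has a $d$-dimensional component of algebraic dimension zero.
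\end{lem}

\begin{proof}
Choose a $C^\infty$ retraction onto $U$ of a tubular neighbourhood. Together with $\pi$, it gives a diffeomorphism from a neighbourhood of $U$ in $\sX$ onto a neighbourhood $\mathscr U$ of $U \times \{0\}$ in $U \times S$. For any sequence $s_k \to 0$, the sets $U_k = \{ x \mid (x,s_k) \in \mathscr U \}$, with the complex structures of the fibres, form a perturbation of $U$. If all $d$-dimensional components of $\sX_{s_k}$ have non-constant meromorphic functions, then $U_k$ has one that is nowhere locally constant. This happens for only finitely many $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nearby}]
Suppose that the conclusion fails along a sequence $s_k \to 0$. We are free to make a base change that is proper and surjective over a neighbourhood of $0$. Indeed, a subsequence of $(s_k)$ lifts to a convergent sequence, we take its limit as the new base point, and the fibres do not change. In particular, we may assume that $S$ is smooth.

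In case~\ref{nearby.1}, the fibre $\sX_0$ is smooth along a non-empty Zariski-open subset of $C$. By flatness, so is $\pi$. This contradicts Lemma~\ref{submersion}.

In case~\ref{nearby.2}, we remove the multiplicity by a form of Abhyankar's lemma. Choose $x \in C$ at which $(\sX_0)_{\mathrm{red}}$ is smooth, and functions $z = (z_1, \dots, z_d)$ on $\sX$ near $x$ that restrict to coordinates on $C$ centred at $x$. By flatness, $\sX$ has pure dimension $\dim S + d$ near $x$. After shrinking $S$, the map $(\pi,z)$ makes a neighbourhood of $x$ in $\sX_{\mathrm{red}}$ into a finite branched cover of $S \times D$, where $D$ is a polydisc. This cover is \'etale outside the zero set of some non-zero holomorphic function
\[ b(s,z) = \sum_\nu b_\nu(s) z^\nu. \]
By a modification of $S$, we make the ideal generated by the $b_\nu$ principal, with a monomial $M(s)$ as generator near the new base point. Then $b = M(s) \, b'(s,z)$ with $b'(0,\cdot) \not\equiv 0$. Replace $D$ by a small polydisc around a point where $b'(0,\cdot) \ne 0$, and shrink $S$. The pulled-back cover is now \'etale outside $\{M = 0\}$.

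Extract roots of sufficiently divisible order of the coordinates on $S$. After this base change, the cover is trivial outside $\{M = 0\}$. By Riemann's extension theorem, one of its sheets extends to a holomorphic section $S \times D \to \sX$ of $(\pi,z)$. The image is a smooth local branch of $\sX_{\mathrm{red}}$.

Let $\sX'$ be the normalization of $\sX_{\mathrm{red}}$. It contains $S \times D$ as an open subset. The component $C'$ of $\sX'_0$ through $\{0\} \times D$ is finite and surjective over $C$. The smooth locus of $\sX' \to S$ is Zariski-open and meets $C'$, so by assumption it contains a barren open subset of $C'$. By Lemma~\ref{submersion}, for $k \gg 0$ the fibre $\sX'_{s_k}$ has a $d$-dimensional component of algebraic dimension zero. Its image under the finite map to $\sX_{s_k}$ has the same dimension, and again has algebraic dimension zero. This is a contradiction.
\end{proof}

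\section{A double structure on $X_{\mathrm{GS}}$ is approximable}

We keep the notation of Construction~\ref{ex1}. Rigidity in that example depends on the group $G$, and a multiple fibre allows the general fibre to lose part of this symmetry.

\begin{thm}[Approximating a double fibre] \label{double}
There is a proper flat family over a disc whose central fibre has reduction $X_{\mathrm{GS}}$ and multiplicity two, and whose projective fibres accumulate at $0$.
\end{thm}

\begin{proof}
We first deform $A$. Write $V \otimes \CC = \bigoplus_\sigma V_\sigma$, where $\sigma$ runs through the $2n$ embeddings of $K$ and $V_\sigma = \CC^2$. One coordinate vector $e_\sigma$ of $V_\sigma$ has type $(0,1)$ for $I$. Call the other one $e'_\sigma$. For $t$ in a small polydisc $D \subset \CC^{2n}$, let $I_t$ be the complex structure with
\[ V_t^{0,1} = \bigoplus_\sigma \CC \, (e_\sigma + t_\sigma e'_\sigma). \]
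This subspace is isotropic for $a_1$ and $a_2$, so both forms have type $(1,1)$ for $I_t$. The two generators $(-1,1)$ and $(1,-1)$ of $G$ conjugate $I_t$ into $I_{-t}$.

The $I_t$ fill a neighbourhood of $I$ in the conjugacy class of $R = \left( \begin{smallmatrix} 0 & -1 \\ 1 & 0 \end{smallmatrix} \right)$ in the group $\mathrm{SL}_2(K_\R) = \mathrm{SL}_2(\CC)^n$. This group is generated by elementary matrices, so $\mathrm{SL}_2(K)$ is dense in it. Hence $I_t \in \mathrm{SL}_2(K)$ for all $t$ in a dense subset $D^{\mathrm{alg}} \subset D$. For such $t$, the complex structure is rational. Then $(A,I_t)$ is isogenous to a power of $\CC/\Z[i]$, so it is projective.

Next we deform $Y$. The total space of the holomorphic family of tori $(A,I_t)$ is the manifold $A \times D$, with the structure $I_t$ on the first factor and the standard one on the second. Pull back $\sP$ and $\sP_\phi$, with their Chern connections, by the $C^\infty$ projection to $A$. The curvature forms have type $(1,1)$, so the pullbacks are holomorphic line bundles. This makes $Y \times D \to D$ a holomorphic family, whose fibres over $D^{\mathrm{alg}}$ are projective.

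The action of a generator $g$ on $Y$ comes from isomorphisms $g^* \sP \cong \sP^{-1}$ and $g^* \sP_\phi \cong \sP_\phi^{-1}$. These are parallel, since a metric with constant curvature form is unique up to a scalar. So $G$ acts holomorphically on $Y \times D$, with both generators acting on $D$ by $-1$.

Let $\Delta$ be the unit disc and $z_k = 2^{-k}$. There is an odd holomorphic map $f \colon \Delta \to D$ with $f(z_k) \in D^{\mathrm{alg}}$ for all $k \ge 1$. To see this, put
\[ f(z) = \sum_{k \ge 1} c_k \, z \prod_{j<k} (z^2 - z_j^2). \]
The value $f(z_k)$ depends only on $c_1, \dots, c_k$, and $c_k$ enters with a non-zero coefficient. So the vectors $c_k \in \CC^{2n}$ can be chosen inductively, and as small as we wish.

Let $\sY \to \Delta$ be the pullback of $Y \times D$ by $f$. Since $f$ is odd, $G$ acts on $\sY$, and the function $z^2$ is invariant. It defines a proper morphism $\sY/G \to \Delta$, which is flat because $\sY/G$ is reduced and irreducible. The reduction of the central fibre is $Y/G$. At a general point of $Y$ the action is free and the fibre is given by $z^2 = 0$, so the multiplicity is two. The fibre over $z_k^2$ is the quotient of the projective manifold $\sY_{z_k}$ by the involution $(-1,-1) \in G$, and hence it is projective.
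\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{mult}}

Let $d \ge 6$, and carry out Construction~\ref{ex2} with $e = d - 2$. The quotient $Y/G$ is uniruled, and it is K\"ahler by~\cite[Ch.~IV, Cor.~1.2]{Var89}. Let $X \to Y/G$ be a projective resolution. Then $X$ is a uniruled compact K\"ahler manifold of dimension $d$.

The space $Y/G$ is the quotient of the simply connected manifold $Y \times_A V$ by $\Lambda \rtimes G$. This group is generated by the elements lying over $\bi \in G$. Each of them has a fixed point in $V$, and hence on the zero section. So $Y/G$ is simply connected by~\cite{Arm68}. It has quotient singularities, so $X$ is simply connected by~\cite{Tak03}.

By Proposition~\ref{examples} and Corollary~\ref{barren}, both $X$ and $X_{\mathrm{Voi}}$ are generically barren. This gives~\ref{main.local}. All their bimeromorphic models are generically barren too, so~\ref{main.comp} follows from case~\ref{nearby.1} of Theorem~\ref{nearby}. Statement~\ref{main.model} is a consequence of~\ref{main.comp}. This proves Theorem~\ref{main}.

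For~\ref{mult.no}, let $X$ be the manifold $Y$ of Construction~\ref{ex3} with $e = (d-4)/2$. By Proposition~\ref{covers}, case~\ref{nearby.2} of Theorem~\ref{nearby} applies. Finally, \ref{mult.yes} is Theorem~\ref{double}. \qed

\end{document}
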